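\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\vone}{\vspace{.1in}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\rad}{\mathrm{rad}}
\algtext*{EndWhile}
\algtext*{EndFor}
\algtext*{EndIf}

\begin{document}
\title{Finding $k$ Simple Shortest Paths for All Pairs\\ in Almost Cubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds the $k$ simple shortest paths for every pair of vertices of an $n$-vertex directed graph in $n^{3+o(1)}$ time. The bound holds for every constant $k$, and more generally for $k=n^{o(1)}$, with integer edge weights as large as $2^{n^{o(1)}}$. Cubic time was known for $k\le 2$. On dense graphs, the bounds of Agarwal and Ramachandran are $O(n^4)$ for $k=3$ and $O(n^5)$ for $k=4$, and for larger $k$ it was better to treat each pair separately. They left faster algorithms for $k>2$ as their main open question. On dense graphs our algorithm handles all pairs in about the time that Yen's algorithm takes for one.

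The algorithm rests on two results about edge failures in directed graphs. The first computes shortest path trees for a large batch of failure sets in almost linear amortized time per tree, however dense the graph is. The second is a directed restoration lemma: every shortest path that avoids a few failed edges is a concatenation of $n^{o(1)}$ edges and shortest paths taken from a small fixed family of subgraphs.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ edges and nonnegative edge weights. The \emph{$k$ simple shortest paths} problem ($k$-SiSP) asks for the $k$ lightest paths from one given vertex to another that repeat no vertex, or for all such paths if there are fewer than $k$. This paper is about the all-pairs version, $k$-APSiSP.

The difficulty lies in the requirement that the paths be simple. Without it, Eppstein's algorithm~\cite{Eppstein98} handles all pairs in $\tilde O(mn+kn^2)$ time, where $\tilde O$ hides polylogarithmic factors. With it, the algorithms of Yen~\cite{Yen71} and of Gotthilf and Lewenstein~\cite{GL09} take $\tilde O(kmn)$ time for a single pair. Better single-pair bounds are known for undirected graphs~\cite{KIM82}, for unweighted graphs~\cite{RZ12}, and for approximate solutions~\cite{Bernstein10}. In weighted directed graphs, 2-SiSP is already equivalent to all-pairs shortest paths (APSP) under subcubic reductions~\cite{WW10}.

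Minieka~\cite{Minieka74} pointed out in 1974 that the all-pairs problem becomes much harder for simple paths. Running Yen's algorithm on every pair takes $\tilde O(kmn^3)$ time. Agarwal and Ramachandran~\cite{AR15} showed that the pairs can share work. They solved 2-APSiSP in $\tilde O(mn)$ time and 3-APSiSP in $\tilde O(mn^2)$ time. Their method loses a factor of $n$ with each further path, so it gains nothing over Yen's algorithm once $k\ge4$. Alman and Vassilevska Williams~\cite{AV26} recently gave a truly subcubic algorithm for APSP. Using it in the pair-by-pair method lowers the exponent 5 of the dense case, but only slightly.

Simple shortest paths are closely tied to edge failures, since the $k$-th path is a shortest path after $k-1$ suitable edges are removed. Exact distance oracles of near-quadratic size were given for one failure in~\cite{DTCR08,BK09}, for two failures in~\cite{DP09}, and for any constant number of failures in undirected graphs by Dey and Gupta~\cite{DG24}, who built on Duan and Ren~\cite{DR22}. The algebraic oracles of~\cite{BS19} allow many failures in directed graphs, but their cost grows polynomially with the weights. Harada and Terao~\cite{HT26} compute all distances under all sets of $f\ge2$ failures in $O(n^{f+2})$ time. Our situation is different. We must treat about $n^2$ failure sets, each with several edges, and can spend only about $n$ time on each, preprocessing included.

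Throughout, $G$ has no loops or parallel edges, and its weights are integers in $[0,M]$ with $M\ge 1$.\footnote{Negative integer weights are allowed if there is no negative cycle, by Johnson's transformation~\cite{Joh77}. For paths in an undirected graph, replace each edge by two opposite edges.}

\subsection{Our Contributions}

1. {\it Computing $k$ simple shortest paths for all pairs.}
We show that the exponent of $k$-APSiSP does not grow with $k$: the problem can be solved in $n^{3+o(1)}$ time whenever $k$ and $\log M$ are $n^{o(1)}$. The same bound follows for finding the $k$ simple shortest cycles through every vertex ($k$-AVSiSC). Table~\ref{table1} compares these bounds with earlier ones.

The algorithm lists every path explicitly, and for this form of output its exponent is optimal. If two paths on $n/3$ vertices each are joined by $k\le n/3$ parallel two-edge routes, the output has size $\Omega(kn^3)$. We do not claim optimality when only the weights are wanted. In particular, we do not obtain $\tilde O(mn)$ time on sparse graphs.

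\vone
2. {\it Shortest path trees under many failure sets.}
Dijkstra's algorithm spends up to $n^2$ time on each failure set. We show that in a large batch of such computations it is almost always enough to inspect $n^{o(1)}$ edges into each vertex. Earlier members of the batch supply these edges, together with a proof that no other edge is needed (Section~\ref{sec:batch}).

\vone
3. {\it A restoration lemma for directed graphs.}
In an undirected graph, a shortest path avoiding $k$ edges consists of at most $k+1$ shortest paths of $G$ and $k$ single edges~\cite{ABKCM02}; see~\cite{BW23} for refinements. This fails in directed graphs, where one failed edge can offer a shortcut to every edge of the path. We show that a decomposition with $n^{o(1)}$ pieces exists if the pieces may come from a few fixed subgraphs of $G$ (Section~\ref{sec:restore}).

\begin{table}[t]
\small
\centering
\begin{tabular}{|l|l|l|}
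\hline
{\sc Problem} & {\sc Earlier Bound} & {\sc New Bound}\\
\hline\hline
2-APSiSP & $\tilde O(mn)$ \cite{AR15} & ---\\
3-APSiSP & $\tilde O(mn^2)$ \cite{AR15} & $n^{3+o(1)}$\\
$k$-APSiSP, $k\ge4$ & $\tilde O(kmn^3)$ \cite{Yen71,GL09} & $n^{3+o(1)}$\\
$k$-APSiSP, undirected, $k\ge3$ & $\tilde O(kmn^2)$ \cite{KIM82} & $n^{3+o(1)}$\\
$k$-AVSiSC, $k\ge3$ & $\tilde O(kmn^2)$ \cite{AR15} & $n^{3+o(1)}$\\
\hline
\end{tabular}
\caption{Bounds that do not use fast matrix multiplication. Graphs are directed unless stated otherwise. The new bounds are randomized and assume $k+\log M=n^{o(1)}$. The earlier bounds are deterministic and allow real weights.}\label{table1}
\end{table}

\vone
\noindent
{\bf Earlier Ideas That We Use.}
Reducing the next path to second-shortest-path computations follows Yen~\cite{Yen71}, Lawler~\cite{Lawler72}, and Roditty and Zwick~\cite{RZ12}. We twice use the \emph{maximizer} idea of Duan and Ren~\cite{DR22}: a path that is lighter than the answer for some failure set must contain an edge of that set. We choose maximizers from random samples and analyze them in the manner of Clarkson~\cite{Clarkson95}. Section~\ref{sec:restore} uses the girth argument from greedy and fault-tolerant spanners~\cite{ADDJS93,BP19}, a hierarchy of shrinking vertex sets as in~\cite{DP20}, and random priorities as in~\cite{BK09}. The recursion along a path in Section~\ref{sec:through} is inspired by Bernstein's approximation algorithm~\cite{Bernstein10}, although ours is exact.

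\vone
\noindent
{\bf Main Theorems.}
In the following statements $\lambda=k+\log(nM)$, and $h$ is any integer with $1\le h\le\lceil\log n\rceil$. Logarithms are to base 2. The algorithms are randomized and correct with high probability.

\begin{theorem}\label{thm:main}
The $k$ simple shortest paths for all pairs of vertices can be listed in $n^{3+2/h}\lambda^{O(h)}$ time. For $\lambda\le n$, taking $h=\lceil\sqrt{\log n/\log\lambda}\,\rceil$ gives time $n^3\cdot2^{O(\sqrt{\log n\log\lambda})}$.
\end{theorem}

\begin{theorem}\label{thm:batch}
Given $Q$ pairs $(s,F)$, where $s\in V$ and $F$ is a set of at most $k$ edges, we can compute a shortest path tree from $s$ in $G-F$ for every pair in total time $(n^3+Qn^{1+1/h})\lambda^{O(h)}$.
\end{theorem}

\begin{theorem}\label{thm:restore}
Suppose the weights are positive. There are induced subgraphs $G_0\subseteq\dots\subseteq G_{h-1}=G$ with the following property. For every set $F$ of at most $k$ edges, every shortest path in $G-F$ is a concatenation of at most $n^{1/h}\lambda^{O(h)}$ pieces, each of which is a single edge or a shortest path in some $G_j$.
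\end{theorem}

\section{The $k$-APSiSP Algorithm}\label{sec:apsisp}

The algorithm starts with APSP and then works in $k-1$ rounds, each of which finds one more path for every pair. Section~\ref{sec:next} reduces a round to $O(kn^2)$ problems of finding a cheapest detour. Section~\ref{sec:best} solves these problems together, using three tools that are proved in Sections~\ref{sec:batch}--\ref{sec:through}.

\vone
\noindent
{\bf Notation.}
Paths are simple, while walks may repeat vertices. We write $P[a,b]$ for a subpath and $\circ$ for concatenation. The distance from $u$ to $v$ in $G-F$ is $d_F(u,v)$, and $F+e$ means $F\cup\{e\}$. We fix
\[
f=k+\lceil\log n\rceil,\qquad K=\lceil(4n)^{1/h}\rceil=O(n^{1/h}).
\]
No failure set below has more than $f$ edges. The notation $O^*$ hides factors $\lambda^{O(h)}$. All our batches of subproblems have size $n^{O(f)}$, so logarithms of batch sizes are hidden as well.

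\vone
\noindent
{\bf Breaking ties.}
Let $X=n^{4f+10}$. Replace each weight $w(e)$ by $2(nXw(e)+\xi(e))$, where the $\xi(e)$ are independent and uniform in $\{1,\dots,X\}$. This preserves every strict inequality between the weights of two paths. From now on $w$ denotes the new weights, which are positive and even. Let $B=1+\sum_e w(e)$. All numbers that we use have $O(\log B)=\lambda^{O(1)}$ bits. With probability at least $1-n^{-6}$ the following holds.

\begin{quote}
(U) Let $|F|,|F'|\le f$. If a shortest $u$-$v$ path in $G-F$ and a shortest $u$-$v$ path in $G-F'$ have the same weight, then they are the same path.
\end{quote}

This is the usual isolation argument~\cite{MVV87}. Fix $u,v,F,F'$, and consider the family of $u$-$v$ paths that avoid $F$ or avoid $F'$. A violation of (U) gives two lightest members, so some edge $e$ lies on one and not on the other. Once the other weights are fixed, this happens for at most one value of $\xi(e)$. There are at most $n^{4f+4}$ choices of $u,v,F,F',e$.

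We assume (U) from here on, and write $\pi_F(u,v)$ for the shortest $u$-$v$ path in $G-F$. Under (U) all our procedures are always correct, and we bound their expected time. Stopping at twice that bound and restarting, at most $O(\log n)$ times, gives the theorems as stated.

\subsection{The Next-Paths Procedure}\label{sec:next}

\begin{definition}\label{def:instance}
An \emph{instance} is a pair $(F,I)$, where $|F|\le k$ and $I$ is a shortest path in $G-F$ with at least one edge. Let $u$ and $v$ be the first and last vertices of $I$.\\
(i) For an edge $e$ of $I$, let $\delta_e(F,I)=d_{F+e}(u,v)-w(I)$. Let $\delta(F,I)=\min_e\delta_e(F,I)$, which may be infinite. An edge that attains the minimum is a \emph{best edge}.\\
(ii) A \emph{bypass} of $e$ is a walk $D$ in $G-(F+e)$ from $p$ to $q$, where $I[p,q]$ is a subpath of $I$ containing $e$. Its \emph{excess} is $w(D)-w(I[p,q])$. A \emph{detour} is a bypass that is a path and has no edge and no inner vertex on $I$.
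\end{definition}

\begin{lemma}\label{lem:detour}
Let $(F,I)$ be an instance and $e$ an edge of $I$.\\
(i) Every bypass of $e$ has excess at least $\delta_e(F,I)$.\\
(ii) If $\delta_e(F,I)$ is finite, then $\pi_{F+e}(u,v)=I[u,p]\circ D\circ I[q,v]$ for a detour $D$ that bypasses $e$, and $\delta_e(F,I)\ge2$.
\end{lemma}
\begin{proof}
For (i), a bypass $D$ gives the walk $I[u,p]\circ D\circ I[q,v]$ in $G-(F+e)$. For (ii), let $p$ be the last vertex of $\pi_{F+e}(u,v)$ that lies on $I$ before $e$. Let $q$ be the next vertex of this path that lies on $I$. The part $D$ from $p$ to $q$ is a detour. Replacing the other two parts by $I[u,p]$ and $I[q,v]$ does not increase the weight, so by (U) it changes nothing. Finally, $\delta_e(F,I)$ is even, and it is nonzero by (U).
\end{proof}

\begin{lemma}\label{lem:glue}
Let $(F,R)$ be an instance and $I$ a subpath of $R$ with at least one edge. Consider the first edge of $I$, the last edge of $I$, and any best edge of $(F,I)$. One of these three minimizes $\delta_e(F,R)$ over the edges $e$ of $I$.
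\end{lemma}
\begin{proof}
Let $e$ attain the minimum, which we may assume is finite. Let $D$ be its detour from Lemma~\ref{lem:detour}(ii), with ends $p$ and $q$. If $R[p,q]$ contains the first or last edge of $I$, then $D$ bypasses that edge too, and we are done. Otherwise $R[p,q]$ lies inside $I$, so $\delta(F,I)\le\delta_e(F,R)$. A best edge of $(F,I)$ has a bypass of excess $\delta(F,I)$, which is also a bypass in $(F,R)$.
\end{proof}

Suppose we know the $i<k$ lightest paths from $x$ to $y$. Arrange them in a trie, whose nodes are their prefixes. Cutting the trie at its branching nodes divides it into fewer than $2i$ \emph{chains}, and we identify each chain with the corresponding path of $G$. Fix a chain $I$. Every known path that does not run through this chain leaves the trie path from the root to the bottom of $I$ by some edge. Let $F_I$ be the set of these edges. Then $|F_I|<i$.

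\begin{lemma}\label{lem:trie}
(i) The lightest known path $R_I$ through a chain $I$ equals $\pi_{F_I}(x,y)$. In particular, $(F_I,I)$ is an instance.\\
(ii) Consider the paths $\pi_{F_I+e}(x,y)$ that exist, over all chains $I$ and all edges $e$ of $I$. None of them is known, and the lightest of them is a lightest unknown $x$-$y$ path. If none exists, then all $x$-$y$ paths are known.
\end{lemma}
\begin{proof}
Each edge of $F_I$ starts at a vertex that $R_I$ leaves by a different edge. Since $R_I$ is simple, it avoids $F_I$. Any lighter $x$-$y$ path is known and does not run through the chain, so it contains an edge of $F_I$. This proves (i).

Every known path contains an edge of $F_I+e$, so the paths in (ii) are unknown. Conversely, let $P$ be any unknown path, and consider its longest prefix that is a node of the trie. This node is not a leaf. Let $e$ be a trie edge leaving it, and let $I$ be the chain of $e$. Each edge of $F_I+e$ starts at a vertex of this prefix, and $P$ leaves that vertex by a different edge. So $P$ avoids $F_I+e$, and $w(P)\ge d_{F_I+e}(x,y)$.
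\end{proof}

Lemma~\ref{lem:trie}, together with Lemma~\ref{lem:glue} applied to $(F_I,R_I)$, shows that the following procedure carries out one round.

\begin{algorithm}[H]
\small
\begin{algorithmic}[1]
\State For each pair $x\ne y$ and each chain $I$ of its trie, form the instance $(F_I,I)$
\State Call {\sc Best-Edges} (Section~\ref{sec:best}) on all these instances
\State For each instance, compute $\pi_{F_I+e}(x,y)$ for its first, last and best edge $e$, using Theorem~\ref{thm:batch}
\State For each pair, add the lightest path obtained, if there is one, to its known paths
\end{algorithmic}
\caption{{\sc Next-Paths}}
\end{algorithm}

\subsection{Computing Best Edges}\label{sec:best}

Trying every edge of every instance would take up to $kn^3$ shortest path computations, and we can afford only about $n^2$. We therefore cut the paths $I$ into segments drawn from a small common stock. Only a few instances per segment are solved by trying every edge. Each of the others is reduced to finding the cheapest detour through a few given vertices. The next two lemmas supply these steps, and are proved in Sections~\ref{sec:restore} and~\ref{sec:through}.

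\begin{lemma}\label{lem:segments}
Given $N$ instances, we can cut their paths into \emph{segments} in $O^*(n^3+Nn)$ time so that the following hold in expectation. The number of segments, counted with repetition, is $O^*(KN)$. The distinct segments have $O^*(n^2)$ edges in total.
\end{lemma}

An \emph{offer} for an instance $(F,I)$ is a pair $(\gamma,e)$, where $e$ is an edge of $I$ and $\delta_e(F,I)\le\gamma\le\infty$. If $\gamma=\delta(F,I)$, then $e$ is a best edge.

\begin{lemma}\label{lem:through}
Given $Q$ triples $(F,I,z)$, where $(F,I)$ is an instance and $z\in V$, we can compute an offer for each in expected total time $O^*(n^3+QKn)$. If $z$ lies on a detour of excess $\delta(F,I)$, then the offer has $\gamma=\delta(F,I)$.
\end{lemma}

\begin{algorithm}[H]
\small
\begin{algorithmic}[1]
\State Apply Lemma~\ref{lem:segments}. For each input $(F,I)$ and each segment $\sigma$ of $I$, create an unsolved instance $(F,\sigma)$
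\While{some instance $(F,\sigma)$ is unsolved}
  \ForAll{distinct segments $\sigma$ that have an unsolved instance}
    \State Pick one of its unsolved instances $(F^*,\sigma)$ uniformly at random as the \emph{pivot}
    \State Try every edge of $\sigma$ to find $\delta^*=\delta(F^*,\sigma)$ and a best edge $e^*$ \label{st:pivot}
    \State If $\delta^*<\infty$, let $P^*$ be the shortest path between the ends of $\sigma$ in $G-(F^*+e^*)$
    \ForAll{unsolved instances $(F,\sigma)$, including the pivot}
      \State For each tail $z$ of an edge of $F^*$, get an offer for $(F,\sigma,z)$ from Lemma~\ref{lem:through} \label{st:through}
      \State {\bf if} $\delta^*=\infty$ or $P^*$ avoids $F$ {\bf then} add the offer $(\delta^*,e^*)$ \label{st:reuse}
      \State {\bf if} there is an offer with $\gamma\le\delta^*$ {\bf then} mark $(F,\sigma)$ solved, with the edge of its least offer
    \EndFor
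  \EndFor
\EndWhile
\State For each input $(F,I)$, evaluate $\delta_e(F,I)$ at the first, last and best edge of each of its segments, and return an edge of least value \label{st:glue}
\end{algorithmic}
\caption{{\sc Best-Edges}}
\end{algorithm}

In each iteration of the while loop, Step~\ref{st:pivot} is carried out for all segments by one application of Theorem~\ref{thm:batch}, and Step~\ref{st:through} by one application of Lemma~\ref{lem:through}. Step~\ref{st:glue} is one more application of Theorem~\ref{thm:batch}.

\begin{lemma}\label{lem:best}
Given at most $2kn^2$ instances, {\sc Best-Edges} finds a best edge of each in expected time $O^*(K^2n^3)$.
\end{lemma}
\begin{proof}
Consider an unsolved instance $(F,\sigma)$ in some iteration, and put $\delta=\delta(F,\sigma)$. The pair added in Step~\ref{st:reuse} is a valid offer, so all offers have $\gamma\ge\delta$. If $\delta>\delta^*$, the instance therefore stays unsolved. We claim that if $\delta\le\delta^*$, some offer has $\gamma=\delta$.

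If $\delta=\infty$, Step~\ref{st:reuse} provides it. Otherwise let $e$ be a best edge of $(F,\sigma)$, and let $P$ be the shortest path between the ends of $\sigma$ in $G-(F+e)$. Suppose $P$ contains an edge of $F^*$. Since $\sigma$ avoids $F^*$, this edge lies on the detour of $P$, and Step~\ref{st:through} provides the offer. Suppose instead that $P$ avoids $F^*$. Then $\delta^*\le\delta$, so $\delta^*=\delta$, and $P=P^*$ by (U). Hence $P^*$ avoids $F$, and Step~\ref{st:reuse} provides the offer.

Thus an iteration correctly solves exactly the instances with $\delta\le\delta^*$. Step~\ref{st:glue} is then correct by Lemma~\ref{lem:glue}.

The pivot is uniformly random, so in expectation at most half of the unsolved instances of a segment survive an iteration. The expected number of iterations is therefore $O(\log(kn))$, however the paths were cut. By Lemma~\ref{lem:segments}, Step~\ref{st:pivot} needs $O^*(n^2)$ shortest path trees per iteration, Step~\ref{st:through} has $O^*(Kn^2)$ triples per iteration, and Step~\ref{st:glue} needs $O^*(Kn^2)$ trees, all in expectation. Each tree or triple costs $O^*(Kn)$, and each batch costs an additional $O^*(n^3)$. Grouping equal segments and Step~\ref{st:reuse} fit within the same bound.
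\end{proof}

\noindent
{\it Proof of Theorem~\ref{thm:main}.}
Compute APSP in $O^*(n^3)$ time and call {\sc Next-Paths} $k-1$ times. By Lemma~\ref{lem:best} and Theorem~\ref{thm:batch}, the total time is $O^*(K^2n^3)=n^{3+2/h}\lambda^{O(h)}$. \hfill$\square$

\subsection{Generating $k$ Simple Shortest Cycles}

The simple cycles through an edge $(u,v)$ correspond to the paths from $v$ to $u$. A simple cycle through a vertex $v$ uses exactly one edge into $v$, so the lists for these edges can be merged into a list for $v$. Theorem~\ref{thm:main} thus gives the following.

\begin{theorem}
The $k$ simple shortest cycles through every edge and through every vertex of a directed graph can be listed in $n^{3+2/h}\lambda^{O(h)}$ time.
\end{theorem}

\section{Shortest Paths under Many Failure Sets}\label{sec:batch}

We prove a local version of Theorem~\ref{thm:batch}, in which the distances are truncated and only some of them are unknown. Section~\ref{sec:through} needs this generality.

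A function $U:V\to\mathbb Z$ is \emph{feasible} for a graph if $U(b)\le U(a)+w(a,b)$ for each of its edges $(a,b)$. Constant functions are feasible, and so is the minimum of two feasible functions. If $U$ is feasible for a graph, then $-U$ is feasible for the reversed graph.

\begin{definition}\label{def:job}
A \emph{job} consists of a set $W$ of at most $f$ failed edges, a source $s$, an integer offset $o$, a \emph{ceiling} $U$ that is feasible for $G-W$, and a set $Z\subseteq V-\{s\}$. Its \emph{solution} is the function
\[
g(v)=\min\{o+d_W(s,v),\,U(v)\}.
\]
We are given access, in $O^*(1)$ time per value, to $U$ on $Z$ and to $g$ outside $Z$. The task is to compute $g$ on $Z$.
\end{definition}

\begin{lemma}\label{lem:jobs}
Any $Q$ jobs, with sets $Z_1,\dots,Z_Q$, can be solved in expected time $O^*(n^3+Q+K\sum_i|Z_i|)$.
\end{lemma}

\subsection{Guides}

Fix a vertex $b$, and consider a job with $b\in Z$. Its solution $g$ is feasible for $G-W$. We say that $b$ is \emph{reached} if $g(b)<U(b)$. In that case the job's \emph{last edge} is the last edge of $\pi_W(s,b)$. Otherwise the job has no last edge. The job's \emph{profile} at $b$ is the function
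\[
\psi(a)=\min\{g(b)+1,\,U(b)\}-g(a).
\]

\begin{lemma}\label{lem:profile}
Let $a\ne b$. Every $a$-$b$ path in $G$ of weight less than $\psi(a)$ contains an edge of $W$ or ends with the job's last edge.
\end{lemma}
\begin{proof}
Let $P$ be such a path in $G-W$. Feasibility gives $w(P)\ge g(b)-g(a)$. So $b$ is reached and $w(P)=g(b)-g(a)$. We cannot have $g(a)=U(a)$, since then $U(b)\le U(a)+w(P)=g(b)$. Hence $g(a)=o+d_W(s,a)$, and $\pi_W(s,a)\circ P$ is a shortest $s$-$b$ walk in $G-W$. By (U) it is $\pi_W(s,b)$.
\end{proof}

A solved job thus restricts all light paths into $b$, and this information can be used by jobs with other failure sets. We collect it as follows. Let $n_i=\min\{K^i,4n\}$ for $0\le i\le h$, so that $n_0=1$ and $n_h=4n$.

\begin{definition}\label{def:guide}
A \emph{guide} for $b$ is built from a sequence of $4n$ solved jobs with $b\in Z$. For $a\in V$ and $1\le i\le h$, let $\mu_i(a)$ be the largest profile value at $a$ among the first $n_i$ jobs. The first job that attains it is the \emph{$i$-th champion} of $a$. Set $\mu_0(a)=1$.

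Now consider another job with $b\in Z$, with source $s$ and profile $\psi$.\\
(i) The \emph{rank} of $a$ is the least $i\ge0$ with $\mu_i(a)\ge\psi(a)$. It is infinite if there is no such $i$.\\
(ii) The \emph{closure} is the smallest vertex set that contains $s$ and has the following property. If it contains $a$, and $1\le i\le h$ is at most the rank of $a$, then it contains the heads of all failed edges of the $i$-th champion of $a$.\\
(iii) The guide \emph{serves} the job if the closure has no vertex of infinite rank and has at most $\Gamma=(4hfK+1)(f+1)^h$ vertices.
\end{definition}

Note that $\Gamma=O^*(K)$.

\begin{lemma}\label{lem:serve}
Draw $4n+1$ jobs uniformly without replacement from any set of jobs with $b\in Z$. With probability at least $1/2$, the guide built from the first $4n$ serves the last.
\end{lemma}
\begin{proof}
A vertex has infinite rank only if the last job has a strictly larger profile value there than all the others. By symmetry this has probability at most $1/(4n+1)$. So with probability more than $3/4$ all $n$ ranks are finite.

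Let $H_i$ be the set of heads of the failed edges of the first $n_i$ jobs. Call $a$ \emph{critical} if, for some $1\le i\le h$, it lies in $H_i$ and has rank at least $i$. Fix $i$, condition on the job in one of the first $n_i$ positions, and let $a$ be the head of one of its failed edges. If $i\ge2$ and $a$ has rank at least $i$, then the last job is strictly larger at $a$ than each of the first $n_{i-1}$ jobs. Leaving out the job on which we conditioned, it is the strict maximum of at least $n_{i-1}$ exchangeable jobs. This has probability at most $1/n_{i-1}$, a bound that holds trivially for $i=1$. The expected number of critical vertices is therefore at most $\sum_{i=1}^h fn_i/n_{i-1}\le hfK$. With probability at least $3/4$ there are at most $4hfK$.

Suppose both events occur. Every vertex of the closure is obtained from $s$ or from a critical vertex by a sequence of steps, possibly empty, each of which leads to a noncritical vertex. A step that uses an $i$-th champion leads into $H_i$, and hence to a vertex of rank less than $i$. So the champion indices strictly decrease along the sequence. Each index offers at most $f$ choices, and there are at most $(f+1)^h$ such sequences from each starting vertex. The closure thus has at most $\Gamma$ vertices.
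\end{proof}

\subsection{Solving a Job with Guides}

Suppose each vertex has a list of guides, possibly empty. We solve a job by a version of Dijkstra's algorithm that relaxes only \emph{candidate} edges. The vertices outside $Z$ are settled from the start, with their known labels $g$. For each $b\in Z$ and each guide of $b$ we keep a set $C$, initially $\{s\}$. Each $a\in C$ has a counter $i(a)$, which starts at 0. While $b$ is unsettled it has the following pending events.

\begin{itemize}
\item[(E1)] At time $U(b)$: settle $b$ with label $U(b)$.
\item[(E2)] For each guide that has not been dropped and each settled $a$ in its set $C$, at time $g(a)+\mu_{i(a)}(a)$: if $i(a)=h$, drop the guide. Otherwise increase $i(a)$ by one and take the $i(a)$-th champion of $a$. Add the heads of its failed edges to $C$. Make its last edge, if any, and its failed edges into $b$ candidates. Drop the guide if now $|C|>\Gamma$.
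\item[(E3)] For each candidate $(a,b)\notin W$ with $a$ settled, at time $g(a)+w(a,b)$: settle $b$ with this value as its label.
\end{itemize}

A guide is dropped only for the current job. If $b$ has no guides, or once all of them are dropped, we \emph{scan} $b$, which means that all edges into $b$ become candidates. We always execute a pending event of least time, and break ties in the order E1, E2, E3. A newly created E2 event may have an earlier time than events already executed, which does no harm.

\begin{lemma}\label{lem:dijkstra}
Every $b\in Z$ is settled with label $g(b)$, and if $b$ is reached it is settled through the job's last edge. The vertex $b$ is scanned if and only if none of its guides serves the job. The time spent on $b$ is $O^*(1)$, plus $O^*(K)$ per guide, plus $O^*(n)$ if it is scanned.
\end{lemma}
\begin{proof}
Assume that all labels assigned so far are correct, and let $b$ be an unsettled vertex with $g(b)$ least. We claim that $b$ has a pending event of time at most $g(b)$.

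Suppose not. By E1, $b$ is reached. Let $P=\pi_W(s,b)$. By feasibility each vertex $a$ of $P$ has $g(a)=o+d_W(s,a)$, so all vertices of $P$ before $b$ are settled. It suffices to show that the last edge of $P$ is a candidate, since then an E3 event of time $g(b)$ is pending. This is clear if $b$ has been scanned. Otherwise take a guide that has not been dropped. Let $a$ be the last vertex of $P$ other than $b$ that lies in its set $C$, which exists because $s\in C$. The E2 event of $a$ has time greater than $g(b)$, so
\[
\mu_{i(a)}(a)>g(b)-g(a)=w(P[a,b])\ge1 .
\]
Thus $i(a)\ge1$. By Lemma~\ref{lem:profile}, $P[a,b]$ ends with the last edge of the $i(a)$-th champion of $a$, or contains one of its failed edges. The head of such a failed edge lies in $C$ and comes after $a$, so it is $b$. In both cases the last edge of $P$ is a candidate. This proves the claim.

By the claim, the time of the next event is at most $g(b)$ for every unsettled $b$. By feasibility, an event that settles $b$ has time at least $g(b)$. So all labels are correct, and the vertices of $Z$ are settled in nondecreasing order of $g$. A reached vertex is settled by an E3 event, whose edge is the last edge by Lemma~\ref{lem:profile}.

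By the rule for ties, the E2 events of a guide of $b$ that are executed are exactly those of time at most $\min\{g(b),U(b)-1\}$, up to the moment when the guide is dropped. For a vertex $a$ with counter $i$, this condition reads $\mu_i(a)<\psi(a)$. For $i=0$ it implies $g(a)<g(b)$, so $a$ is settled before $b$. Hence, unless the guide is dropped, each counter rises to the rank of its vertex and $C$ grows to the closure. The guide is dropped exactly when it does not serve the job.

A guide executes $O(h\Gamma)$ events, and each creates $O(f)$ others. We keep the events in a heap. An event that depends on an unsettled vertex waits in a list at that vertex. The time bound follows.
\end{proof}

\noindent
{\it Proof of Lemma~\ref{lem:jobs}.}
Solve the jobs in a uniformly random order, starting with no guides. After each job, and for each vertex $b$ that it scanned, record at $b$ the job's failed edges, last edge and profile. This takes $O^*(n)$ time per scan, since $g$ is now available everywhere. Whenever $b$ has $4n$ new records, build a further guide from them, in their order of arrival, in $O^*(n^2)$ time.

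Fix $b$, and let $\mathcal J_0$ be the set of jobs with $b\in Z$. The data of a job at $b$ do not depend on the random order. By Lemma~\ref{lem:dijkstra}, guide number $t+1$ is built from the first $4n$ jobs of $\mathcal J_t$, where $\mathcal J_{t+1}$ consists of the remaining jobs of $\mathcal J_t$ that this guide does not serve. Given the sequences from which the first $t$ guides were built, the order of $\mathcal J_t$ is uniform. By Lemma~\ref{lem:serve}, the expected size of $\mathcal J_{t+1}$ is at most $|\mathcal J_t|/2$.

So in expectation $b$ gets $O(\log(Q+1))$ guides and is scanned $O(n\log(Q+1))$ times. Over all $b$, scans and guide constructions cost $O^*(n^3)$, and using the guides costs $O^*(K\sum_i|Z_i|)$. \hfill$\square$

\vone
\noindent
{\it Proof of Theorem~\ref{thm:batch}.}
Remove duplicate pairs. For each pair $(s,F)$, use the job with $W=F$, $o=0$, $U\equiv B$ and $Z=V-\{s\}$. The last edges form the tree. \hfill$\square$

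\section{Decomposing Replacement Paths}\label{sec:restore}

In this section we prove Theorem~\ref{thm:restore} and Lemma~\ref{lem:segments}. If one failed edge shortcuts two different parts of a path, then it lies on a closed walk with the vertices between those parts. We construct subgraphs in which such closed walks are rarely short.

The \emph{roundtrip distance} of two vertices in a graph is the least weight of a closed walk through both. It is infinite if there is no such walk, and in particular if one of the vertices is absent. A \emph{scale} is a power of two in $[1,4B]$. Let $\Lambda$ be the number of scales, and put
\[
\kappa=2\lceil\log n\rceil+3,\qquad t=2+2f\Lambda K .
\]
The \emph{position} of a vertex on a path is the weight of the prefix that ends there.

\begin{definition}
Let $S\subseteq V$ and let $H$ be a subgraph of $G$. An instance $(F,I)$ has an \emph{$S$-crowd} of scale $\rho$ in $H$ if there are a tail $z$ of an edge of $F$ and $t$ vertices of $S$ on $I$ such that\\
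(i) each of the $t$ vertices has roundtrip distance at most $\rho$ from $z$ in $H$, and\\
(ii) their positions on $I$ differ pairwise by at least $\kappa\rho$.
\end{definition}

\begin{lemma}\label{lem:levels}
Given $N$ instances, we can compute in $O^*(n^3+Nn)$ time vertex sets $S_0=V,S_1,\dots,S_h=\emptyset$ such that, for each $j<h$, no instance has an $S_j$-crowd in $G-S_{j+1}$.
\end{lemma}
\begin{proof}
Given $S_j$, start with $S_{j+1}=\emptyset$ and go through the instances once. If $(F,I)$ has an $S_j$-crowd in the current graph $G-S_{j+1}$, record one such crowd and add the tails of all edges of $F$ to $S_{j+1}$. The instance then has no crowd. Since the graph only shrinks, no instance has a crowd at the end. Each recorded crowd adds a new vertex to $S_{j+1}$, so at most $n$ are recorded.

Suppose $Y\ge1$ of them have scale $\rho$. Form the bipartite graph that joins each of these crowds to its $t$ vertices in $S_j$. It has $tY$ edges and $\nu=|S_j|+Y\le2n$ nodes. We claim that $tY<2\nu$.

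Otherwise it has a subgraph of minimum degree at least 3, and hence a cycle of length at most $2\log\nu+2$. Take the crowd on this cycle that was recorded first, say for $(F,I)$. Let $u$ and $u'$ be its two neighbors on the cycle, with $u$ before $u'$ on $I$. Since $I$ is a shortest path in $G-F$, we have $d_F(u,u')\ge\kappa\rho$. The other crowds on the cycle number at most $\log(2n)$. They were recorded later, and therefore in subgraphs of $G-F$. So any two vertices in one of them are at distance at most $2\rho$ in $G-F$, in both directions. Following the cycle gives $d_F(u,u')\le2\rho\log(2n)<\kappa\rho$, a contradiction.

Hence $Y<2|S_j|/(t-2)$. Summing over the scales gives $|S_{j+1}|\le 2f\Lambda|S_j|/(t-2)=|S_j|/K$. Since $K^h>n$, the set $S_h$ is empty.

For the time bound we use the algorithm of Demetrescu and Italiano~\cite{DI04}. It maintains all distances in a directed graph with nonnegative weights under vertex insertions and deletions, with $O(n^2\log^3n)$ amortized time per update and constant time per query. For each $j$ we make at most $2n$ updates. Given the distances, we test an instance by one greedy pass along $I$ for each $z$ and $\rho$.
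\end{proof}

The \emph{level} of a vertex is the largest $j$ such that $S_j$ contains it. Let $G_j$ be the subgraph induced by the vertices of level at most $j$. Then $G_j\subseteq G-S_{j+1}$ and $G_{h-1}=G$. Call a path \emph{basic} if it is a single edge or a shortest path in some $G_j$.

\begin{lemma}\label{lem:pieces}
For each of the given instances $(F,I)$, the path $I$ is a concatenation of $O^*(K)$ basic paths.
\end{lemma}
\begin{proof}
For a vertex $u$ of $I$ of level $j$, let $\rad(u)$ be the least roundtrip distance in $G_j$ between $u$ and a tail of an edge of $F$. Call a subpath $\Pi$ of $I$ \emph{short} if $w(\Pi)\le\rad(u)$ for all its vertices $u$. Subpaths of short paths are short.

We first delete $O^*(K)$ edges from $I$ so that all remaining subpaths are short. For a scale $\rho$, divide the real line into half-open \emph{cells} of length $\rho/2$. For each $u$ with $\rad(u)$ finite, let $\rho$ be the least scale that is at least $\rad(u)$, and mark the cell of scale $\rho$ that contains the position of $u$. For each marked cell, delete the at most two edges of $I$ that have exactly one end in the cell. The remaining subpath that contains $u$ has weight less than $\rho/2$. If $\rho>1$, then $\rho/2<\rad(u)$. If $\rho=1$, the weight is 0. So all remaining subpaths are short.

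To count the marked cells, fix $j$, a tail $z$ and a scale $\rho$. Consider the level-$j$ vertices of $I$ within roundtrip distance $\rho$ of $z$ in $G_j$. They contain no crowd, so a greedy pass covers their positions by fewer than $t$ intervals of length $\kappa\rho$. Each interval meets at most $2\kappa+1$ cells of scale $\rho$. In all, at most $hf\Lambda t(2\kappa+1)=O^*(K)$ cells are marked.

It remains to split a short path $\Pi$ whose levels are at most $j$. We show by induction on $j$ that its vertices can be partitioned into at most $(f+2)^{j+1}-1$ basic subpaths, where a single vertex counts as a basic path. The edges between these subpaths, and the edges deleted above, are basic as well, so this proves the lemma.

For $j=-1$ the path is empty. Let $j\ge0$, and call the level-$j$ vertices of $\Pi$ \emph{terminals}. If there are none, apply the induction hypothesis. Otherwise let $a$ be the first terminal, and find the first terminal $b$ after it such that $\Pi[a,b]$ is not a shortest path in $G_j$. Output the basic path from $a$ to the terminal preceding $b$, call $\Pi[a,b]$ a \emph{bad stretch}, and repeat from $b$. When there is no such $b$, output the path from $a$ to the last terminal and stop.

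For a bad stretch $\Pi[a,b]$, the graph $G_j$ has a lighter $a$-$b$ path. Since $I$ is shortest in $G-F$, that path passes through a tail $z$ of an edge of $F$. Suppose a later bad stretch $\Pi[a',b']$ has the same $z$. Go from $z$ to $b$ on the first lighter path, from $b$ to $a'$ on $\Pi$, and from $a'$ to $z$ on the second lighter path. This closed walk lies in $G_j$, and its weight is less than
\[
w(\Pi[a,b])+w(\Pi[b,a'])+w(\Pi[a',b'])\le w(\Pi)\le\rad(b),
\]
contradicting the definition of $\rad(b)$.

So there are at most $f$ bad stretches, and we output at most $f+1$ paths. The other vertices of $\Pi$ form at most $f+2$ short paths with levels at most $j-1$. The total number of parts is at most $(f+1)+(f+2)((f+2)^j-1)=(f+2)^{j+1}-1$.
\end{proof}

\noindent
{\it Proof of Theorem~\ref{thm:restore}.}
Lemmas~\ref{lem:levels} and~\ref{lem:pieces} do not use (U), and hold for any positive integer weights. Apply them, with the original weights, to the set of all instances. \hfill$\square$

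\vone
\noindent
{\it Proof of Lemma~\ref{lem:segments}.}
Compute the graphs $G_j$ and their distance tables. Split each $I$ into pieces by repeatedly removing its longest basic prefix. Subpaths of basic paths are basic, so this uses the fewest possible pieces, which is $O^*(K)$ by Lemma~\ref{lem:pieces}.

Let $\mathcal B$ be the set of all subpaths, with at least one edge, of all pieces. Each member of $\mathcal B$ is a shortest path in some $G-F$. By (U), for given $a$, $b$ and $j$, at most one member is a shortest $a$-$b$ path in $G_j$. Hence $|\mathcal B|\le(h+1)n^2$.

Now give the vertices distinct priorities in a uniformly random order. Cut each piece at every vertex whose priority exceeds that of all earlier vertices of the piece, or that of all later ones. In expectation this gives $O(\log n)$ segments per piece. The two ends of a segment have the two highest priorities on it. A member of $\mathcal B$ with $\ell$ edges has this property with probability $2/(\ell(\ell+1))\le1/\ell$. So the expected total number of edges in the distinct segments is at most $|\mathcal B|$. \hfill$\square$

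\section{Detours through a Given Vertex}\label{sec:through}

In this section we prove Lemma~\ref{lem:through}. We describe the computation for one triple $(F,I,z)$ as a collection of jobs in $G$ and in the reversed graph. It has a parameter $\theta$, and we run it for every scale $\theta$. Every run gives valid offers. Write $\delta=\delta(F,I)$. If $\delta$ is finite, then $2\le\delta<B$, so some scale satisfies
\begin{equation}\label{eq:theta}
2\theta\le\delta<4\theta .
\end{equation}
This run will find the required offer.

\subsection{Blocks and Zones}

Let $I=(v_0,\dots,v_L)$, and let $x_i$ be the position of $v_i$. The \emph{blocks} are intervals of indices, arranged in a binary tree of depth at most $\lceil\log n\rceil$. The root is $[0,L]$. A block $[l,r]$ with $l<r$ has children $[l,c]$ and $[c+1,r]$, where $c=\lfloor(l+r)/2\rfloor$, and its \emph{split edge} is $(v_c,v_{c+1})$.

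For a block $J=[l,r]$, let $W_J$ consist of $F$ and the split edges of the proper ancestors of $J$. Then $|W_J|\le f$. The set $W_J$ contains no edge of $I[v_l,v_r]$. It does contain the edges of $I$ just before and just after this subpath, if they exist. Define
\[
\inn_J(a)=x_l+d_{W_J}(v_l,a),\qquad \out_J(a)=d_{W_J}(a,v_r)-x_r .
\]
Since $I[v_l,v_r]$ lies in $G-W_J$, every $i\in J$ satisfies
\begin{equation}\label{eq:slide}
\inn_J(a)\le x_i+d_{W_J}(v_i,a),\qquad \out_J(a)\le d_{W_J}(a,v_i)-x_i .
\end{equation}
In particular, neither function decreases from a block to a child. The \emph{zone} of $J$ is
\[
Z_J=\{a\in V:\ \inn_J(a)+\out_J(a)<\theta\},
\]
and it contains the zones of the children of $J$.

\begin{lemma}\label{lem:disjoint}
If $2\theta\le\delta$, then distinct blocks of the same depth have disjoint zones.
\end{lemma}
\begin{proof}
Suppose $a$ lies in the zones of $J=[l,r]$ and $J'=[l',r']$, where $r<l'$. We claim that $\inn_J(a)+\out_{J'}(a)\ge\delta$. The left side is the weight of the walk $\pi_{W_J}(v_l,a)\circ\pi_{W_{J'}}(a,v_{r'})$ minus $x_{r'}-x_l$. The first half of the walk avoids $(v_r,v_{r+1})$. If the second half does too, the walk is a bypass, and the claim follows from Lemma~\ref{lem:detour}(i). Otherwise the second half visits $v_r$, and its part from $v_r$ onward is a bypass of $(v_{l'-1},v_{l'})$. The preceding part of the walk leads from $v_l$ to $v_r$ in $G-F$, so it has weight at least $x_r-x_l$. The claim follows again.

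Also $\inn_{J'}(a)+\out_J(a)\ge x_{l'}-x_r>0$. So the four terms sum to more than $2\theta$, which contradicts $a\in Z_J\cap Z_{J'}$.
\end{proof}

We compute the zones from the root down, using truncated versions of $\inn_J$ and $\out_J$. Give the root an artificial parent $A$ with $Z_A=V$ and $\bar g_A\equiv-B$. For a block $J$ with parent $A$, let
\[
g_J=\min\{\inn_J,\ \theta-\bar g_A\},\qquad \bar g_J=\min\{\out_J,\ \theta-g_J\}.
\]
By induction, $g_J$ is feasible for $G-W_J$, and $\bar g_J$ is feasible for its reverse.

\begin{lemma}\label{lem:zones}
Let $J$ be a block with parent $A$.\\
(i) $Z_J=\{a: g_J(a)+\bar g_J(a)<\theta\}$.\\
(ii) If $a\notin Z_A$, then $g_J(a)=\theta-\bar g_A(a)$ and $\bar g_J(a)=\bar g_A(a)$.
\end{lemma}
\begin{proof}
We have $\bar g_A\le\out_J$, also when $J$ is the root. In (i), the inclusion $\subseteq$ holds because $g_J\le\inn_J$ and $\bar g_J\le\out_J$. Conversely, let $g_J(a)+\bar g_J(a)<\theta$. Then $\bar g_J(a)=\out_J(a)\ge\bar g_A(a)$. Hence $g_J(a)<\theta-\bar g_A(a)$, so $g_J(a)=\inn_J(a)$ and $a\in Z_J$.

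In (ii), $A$ is a real block. Part (i) for $A$ gives $\inn_J(a)\ge g_A(a)\ge\theta-\bar g_A(a)$, which is the first equation. It follows that $\bar g_J(a)=\min\{\out_J(a),\bar g_A(a)\}=\bar g_A(a)$.
\end{proof}

Thus $g_J$ is the solution of a job in $G$ with source $v_l$ and offset $x_l$. Likewise $\bar g_J$ is the solution of a job in the reversed graph with source $v_r$ and offset $-x_r$. Both jobs have unknown values only on $Z_A$. Here and below we leave the source out of the unknown set, since its value is immediate. After solving the two jobs we find $Z_J$ by inspecting $Z_A$.

\subsection{Distances to $z$}

We next compute $\inn_J(z)$ for the blocks $J$ where it can matter. Let $d_0=d_F(v_0,z)$. If $d_0$ is infinite, then $z$ lies on no detour and we stop. Otherwise we define the following, one depth at a time. The root has the ceiling $U_J\equiv B$. For each block $J=[l,r]$, let
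\begin{align*}
y_J(a)&=\min\{d_{W_J}(a,z),\ U_J(a)\},\\
\alpha_J&=\begin{cases}x_l+y_J(v_l)&\text{if }y_J(v_l)<U_J(v_l),\\ \infty&\text{otherwise.}\end{cases}
\end{align*}
The value of $\alpha$ at the root is $d_0$, so $d_0$ needs no separate computation. Let $T_J$ be the minimum of $d_0+4\theta$ and of the values $\alpha_{J'}$ over all blocks $J'$ that lie entirely to the left of $J$ and have depth at most that of $J$. Both children $J'$ of $J$ get the ceiling
\[
U_{J'}=\min\{U_J,\ T_J+1-g_J\}.
\]
Each $U_J$ is feasible for the reverse of $G-W_J$. So $y_J$ is the solution of a job in the reversed graph with source $z$. Also, $T_J$ does not increase from a block to a child.

\begin{lemma}\label{lem:alpha}
The value $\alpha_J$ is either $\inn_J(z)$ or infinite. If $\inn_J(z)\le T_J$, then $\alpha_J=\inn_J(z)$.
\end{lemma}
\begin{proof}
The first statement is immediate from the definitions. Every proper ancestor $A$ of $J$ has $T_A\ge T_J$, and $g_A(v_l)\le\inn_A(v_l)\le x_l$ by~\eqref{eq:slide}. So $U_J(v_l)\ge\min\{B,\,T_J+1-x_l\}$. If $\inn_J(z)\le T_J$, this exceeds $d_{W_J}(v_l,z)$.
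\end{proof}

Call $J$ \emph{steep} if $\alpha_J\le T_J-\theta$. The next lemma shows that the jobs for $y$ have few unknown values.

\begin{lemma}\label{lem:local}
(i) Each depth has at most four steep blocks.\\
(ii) If $J$ is not steep, $J'$ is a child of $J$, and $a\notin Z_J$, then $y_{J'}(a)=\min\{y_J(a),U_{J'}(a)\}$.
\end{lemma}
\begin{proof}
List the steep blocks of one depth from left to right. The first has $\alpha_J\le d_0+3\theta$, and each later value is smaller than the previous one by at least $\theta$. All values are at least $d_0$. This proves (i).

The right side in (ii) equals $\min\{d_{W_J}(a,z),U_{J'}(a)\}$. It can differ from $y_{J'}(a)$ only if $d_{W_J}(a,z)<U_{J'}(a)$ and $\pi_{W_J}(a,z)$ uses the split edge $(v_c,v_{c+1})$ of $J$. Suppose this is so. The first condition gives $g_J(a)+d_{W_J}(a,z)\le T_J$. Since $J$ is not steep, Lemma~\ref{lem:alpha} gives $\inn_J(z)>T_J-\theta$. By~\eqref{eq:slide},
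\[
d_{W_J}(a,z)=\bigl(d_{W_J}(a,v_c)-x_c\bigr)+\bigl(x_c+d_{W_J}(v_c,z)\bigr)\ge\out_J(a)+\inn_J(z)>\bar g_J(a)+T_J-\theta .
\]
Therefore $g_J(a)+\bar g_J(a)<\theta$, and $a\in Z_J$ by Lemma~\ref{lem:zones}(i).
\end{proof}

The truncation does not lose a cheapest detour.

\begin{lemma}\label{lem:complete}
Let $D$ be a detour from $v_p$ to $v_q$ that contains $z$ and has excess $\delta<4\theta$. Then every block $J$ with $p\in J$ has $\alpha_J\le x_p+w(D[v_p,z])$.
\end{lemma}
\begin{proof}
Let $\eta=x_p+w(D[v_p,z])$ and $\bar\eta=w(D[z,v_q])-x_q$, so that $\eta+\bar\eta=\delta$. The detour uses no edge of $F$ or of $I$, so it avoids $W_J$. By~\eqref{eq:slide}, $\inn_J(z)\le\eta$. By Lemma~\ref{lem:alpha} it suffices to show that $\eta\le T_J$.

Since $I[v_0,v_q]$ is a shortest path in $G-F$, we have $d_0+\bar\eta\ge0$. Hence $\eta\le d_0+\delta<d_0+4\theta$. Next let $J'=[l',r']$ lie to the left of $J$ and have $\alpha_{J'}$ finite. Then $r'<p<q$, and $\pi_{W_{J'}}(v_{l'},z)\circ D[z,v_q]$ is a bypass of $(v_{r'},v_{r'+1})$. Its excess $\alpha_{J'}+\bar\eta$ is at least $\delta$, so $\eta\le\alpha_{J'}$.
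\end{proof}

Now exchange the two directions: reverse $G$ and $I$, and use the mirror image of the same tree of blocks. Positions become $x_L-x_i$, and the zones stay the same. The same computation, with $x_L$ subtracted from its results, gives values $\bar\alpha_J\in\{\out_J(z),\infty\}$. Under the hypothesis of Lemma~\ref{lem:complete}, every block $J$ with $q\in J$ has $\bar\alpha_J\le w(D[z,v_q])-x_q$.

\begin{algorithm}[H]
\small
\begin{algorithmic}[1]
\ForAll{scales $\theta$}
  \For{each depth, from the root down, and in both directions}
    \State Compute $g_J$, then $\bar g_J$, then $Z_J$, for all blocks $J$ of this depth \label{st:zones}
    \State {\bf if} the sizes of these zones sum to more than $n$ {\bf then} abandon this $\theta$ \label{st:abandon}
    \State Compute $y_J$ and $\alpha_J$, then $T_J$, for all blocks $J$ of this depth \label{st:labels}
  \EndFor
  \State For each block with left child $J_1$, right child $J_2$ and split edge $e$, form the pair $(\alpha_{J_1}+\bar\alpha_{J_2},\,e)$
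\EndFor
\State \Return the pair of least value, or $(\infty,e)$ with any edge $e$ of $I$ if no pair was formed
\end{algorithmic}
\caption{{\sc Detour-Through}$(F,I,z)$}
\end{algorithm}

\noindent
{\it Proof of Lemma~\ref{lem:through}.}
Consider a block $[l,r]$ with children $J_1,J_2$ and split edge $e$. Both $W_{J_1}$ and $W_{J_2}$ contain $F+e$. So a finite value $\alpha_{J_1}+\bar\alpha_{J_2}$ is the excess of a bypass of $e$ that leads from $v_l$ through $z$ to $v_r$. By Lemma~\ref{lem:detour}(i), every pair formed is an offer.

Suppose $z$ lies on a detour from $v_p$ to $v_q$ of excess $\delta$. The run whose $\theta$ satisfies~\eqref{eq:theta} is not abandoned, by Lemma~\ref{lem:disjoint}. Take the block with $p\in J_1$ and $q\in J_2$. Lemma~\ref{lem:complete} and its mirror image give $\alpha_{J_1}+\bar\alpha_{J_2}\le\delta$. So the offer returned has value $\delta$.

For the time bound, fix a triple, a scale, a direction and a depth. There are at most $n$ blocks of this depth. For a block with parent $A$, the two jobs in Step~\ref{st:zones} have unknown values only on $Z_A$. By Lemma~\ref{lem:local}(ii) the same holds for the job in Step~\ref{st:labels}, unless $A$ is steep, in which case we treat all of $V$ as unknown. By Step~\ref{st:abandon} and Lemma~\ref{lem:local}(i), the unknown sets have total size $O(n)$.

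We store the computed values in search trees. Any other value of $g_J$, $\bar g_J$, $U_J$ or $y_J$ at a vertex is obtained by going from the root down to $J$ and applying the formulas of Lemmas~\ref{lem:zones}(ii) and~\ref{lem:local}(ii) and the definition of $U_J$. This takes $O^*(1)$ time, as Definition~\ref{def:job} requires.

Finally, we run all $Q$ triples in step. For each scale, direction and depth, their jobs form three batches, one each for $g$, $\bar g$ and $y$. Every job depends only on earlier batches. By Lemma~\ref{lem:jobs}, applied to $G$ or to its reverse, a batch takes expected time $O^*(n^3+QKn)$. There are $O^*(1)$ batches. \hfill$\square$

\section{Conclusion}

For $k$ and $\log M$ subpolynomial in $n$, we have shown the following for directed graphs.

\begin{itemize}
\item The $k$ simple shortest paths for all pairs, and the $k$ simple shortest cycles through all vertices, can be listed in $n^{3+o(1)}$ time.
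\item In a batch of at least $n^2$ failure sets of size at most $k$, a shortest path tree costs $n^{1+o(1)}$ amortized time.
\item With positive weights, every shortest path that avoids $k$ edges consists of $n^{o(1)}$ edges and shortest paths from a few fixed subgraphs.
\end{itemize}

Three questions remain open.

1. Can the weights of the $k$ simple shortest paths for all pairs be computed in $mn^{1+o(1)}$ time for every fixed $k$? Our bound has this form only for dense graphs, because we spend about $n$ time on every failure set.

2. Can the algorithm be made deterministic, or extended to real weights? The dependence on $\log M$ comes from the scales in Sections~\ref{sec:restore} and~\ref{sec:through}.

3. Can the factor $2^{O(\sqrt{\log n\log\lambda})}$ be replaced by a polynomial in $k$ and $\log(nM)$?

\end{document}
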